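\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wg}{\widetilde g}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}
\title{\large\bf Super Ricci flows are the limits of quotients of Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{minipage}{115mm}
{\bf Abstract}. We prove that a family of metrics and potentials on a closed
manifold $M$ is a super Ricci flow for the Witten Laplacian if and only if it is
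a smooth limit of quotients of Ricci flows on closed manifolds $M\times B$ by
isometric group actions. The fibers $B$ are products of spheres and Stiefel
manifolds, and the potential is recovered from their volume. As applications, we
show that every dimension free inequality for the heat semigroup which holds on
all Ricci flows holds on all super Ricci flows, and that, up to scaling, every
smooth path of metrics and potentials is a limit of quotients of Ricci flows.
\end{minipage}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n$, with smooth families of
metrics $g(t)$ and potentials $\phi(t)$, $t\in[0,T]$. The Witten Laplacian and
its Bakry-Emery Ricci curvatures are
\[
L=\Delta-\nabla\phi\cdot\nabla,\qquad Ric(L)=Ric+\nabla^2\phi,\qquad
Ric_{m,n}(L)=Ric(L)-\frac{d\phi\otimes d\phi}{m-n},
\]
where $m>n$. The pair $(g,\phi)$ is a \emph{super Ricci flow} if
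\begin{equation}\label{SRF}
\frac12\frac{\partial g}{\partial t}+Ric(L)\geq0,
\end{equation}
and an \emph{$m$-dimensional super Ricci flow} if the same holds with
$Ric_{m,n}(L)$ in place of $Ric(L)$.

Many estimates for the heat equation along the Ricci flow use only (\ref{SRF}).
Examples are the Wasserstein contraction of McCann and Topping \cite{MT}, the
logarithmic Sobolev inequality of Hein and Naber \cite{HN}, and Gaussian
isoperimetry \cite{Li}. The condition underlies the synthetic theory of Sturm and
Kopfer \cite{St,KS} and Bamler's compactness theory \cite{Ba}. S.~Li and X.-D.~Li
found that it also governs an analogue of Perelman's $W$-entropy \cite{P}.

\begin{theorem}[\cite{LL}]
Let $(g,\phi)$ be an $m$-dimensional super Ricci flow satisfying the conjugate
equation $\partial_t\phi=\frac12\tr\partial_tg$, and let $d\mu=e^{-\phi}dv$. Let
$u>0$ solve $\partial_tu=Lu$ with $\int_Mu\,d\mu=1$, and put
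$H_m=-\int_Mu\log u\,d\mu-\frac m2(1+\log4\pi t)$. Then $W_m=\frac d{dt}(tH_m)$ is
nonincreasing.
\end{theorem}

In \cite{LL} the terms of the $W$-entropy formula are interpreted on a warped
product over $M$, whose Laplacian acts as $L$ on functions of the base. The case
in which the warped product solves the Ricci flow, due to Lott \cite{Lo2}, is
treated there as a separate theory. This raises the question of how far apart the
two theories are: which super Ricci flows come from a Ricci flow in higher
dimension?

\begin{definition}\label{def}{\rm
An \emph{invariant Ricci flow over $M$} is a $G$-invariant solution of
$\partial_t\wg=-2Ric(\wg)$ on $(M\times B)\times[0,T]$. Here $G$ is a compact Lie
group acting trivially on $M$ and transitively on the closed connected manifold
$B$. Its \emph{quotient} is the pair $(g,\phi)$ for which
$\pi:(M\times B,\wg)\to(M,g)$ is a Riemannian submersion and $e^{-\phi(x,t)}$ is
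the volume of $\pi^{-1}(x)$.}
\end{definition}

Such quotients are known to be super Ricci flows; see \cite[Theorem 2]{Lo1},
\cite[Section 8]{Lo2} and \cite[Appendix B]{GKMS}. In the other direction, Lott
\cite[Theorem 3]{Lo1} showed that a fixed weighted manifold with
$Ric_{m,n}(L)\geq K$, where $m-n\geq2$ is an integer, is a limit of warped
products with $Ric\geq K$. There an inequality on the base is lifted to an
inequality on the total space. Our main result lifts the inequality (\ref{SRF})
to the Ricci flow \emph{equation}.

\begin{theorem}\label{main}
Let $(g(t),\phi(t))$, $t\in[0,T]$, be a smooth family of metrics and potentials
on $M$. The following are equivalent.
\begin{enumerate}
\item[(i)] $(g,\phi)$ is a super Ricci flow.
\item[(ii)] There are invariant Ricci flows $(M\times B_i,\wg_i)$, with quotients
$(g_i,\phi_i)$, and smooth functions $c_i(t)$ such that
\[
g_i\to g,\qquad \phi_i+c_i\to\phi\qquad\mbox{in }C^\infty(M\times[0,T]).
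\]
\end{enumerate}
In (ii) each $B_i$ can be taken to be a product of spheres and real Stiefel
manifolds, and the scalar curvatures satisfy
\begin{equation}\label{scal}
R(\wg_i)+c_i'(t)\to\partial_t\phi-\tfrac12\tr\partial_tg .
\end{equation}
\end{theorem}

Thus (\ref{SRF}) is the only closed condition that the Ricci flow imposes on its
quotients. By (\ref{scal}), the conjugate equation of \cite{LL} corresponds to
Ricci flows whose scalar curvature is asymptotically constant in space.

For the first application, let $P_{s,t}$ be the propagator of $\partial_tu=Lu$. A
\emph{heat expression} is a function built from smooth test functions
$u_1,\dots,u_r$ by finitely many of the following operations, at fixed times:
\begin{itemize}
\item composition with a fixed smooth function on an open set of some $\R^k$;
\item $(u,v)\mapsto\langle\nabla u,\nabla v\rangle_{g(t)}$, \ $u\mapsto L_tu$, \
and \ $u\mapsto P_{s,t}u$.
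\end{itemize}
The gradient, Poincar\'e, logarithmic Sobolev and Bobkov inequalities for
$P_{s,t}$ can be stated as the nonnegativity of such expressions.

\begin{corollary}\label{transfer}
Suppose that a heat expression is nonnegative, whenever it is defined, on all
closed Ricci flows of all dimensions (with $\phi=0$). Then the same is true on
all closed super Ricci flows.
\end{corollary}

In particular, no family of such inequalities characterizes the Ricci flow. This
should be compared with the characterizations of Haslhofer and Naber \cite{HaN},
which use parallel transport on path space, and of Erbar, Li and Schultz
\cite{ELS}, which use short time asymptotics.

\begin{corollary}\label{paths}
\begin{enumerate}
\item[(a)] Let $K\in\R$. Then $\frac12\partial_tg+Ric(L)\geq Kg$ if and only if
$(g,\phi)$ is a limit, as in (ii), of quotients of invariant solutions of
$\frac12\partial_t\wg+Ric(\wg)=K\wg$.
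\item[(b)] For every smooth family $(g,\phi)$ and all large $C$, the family
$(e^{Ct}g,\phi)$ is a limit of quotients of invariant Ricci flows.
\item[(c)] Let $\mathcal I(g,\phi)$ be a $C^\infty$-continuous functional of a
metric and a potential on $M$, unchanged by scaling $g$ and by adding constants
to $\phi$. If $\mathcal I$ is nondecreasing along the quotient of every invariant
Ricci flow over $M$, then $\mathcal I$ is constant.
\end{enumerate}
\end{corollary}

By (c), Perelman's scale invariant entropies have no dimension free counterpart
on orbit spaces.

\begin{remark}{\rm
Warped products with flat tori do not suffice for Theorem \ref{main}. For
$\wg=g+\sum e^{2\sigma_j}d\theta_j^2$, the left side of (\ref{SRF}) is
$E=\sum d\sigma_j\otimes d\sigma_j$, and $\partial_t\sigma_j=L\sigma_j$. Bochner's
formula gives $(\partial_t-L)\tr E\leq-2|E|^2$. Hence $\tr E\leq n/2t$, whatever
the dimension of the torus.

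Also, $\dim B_i$ must tend to infinity unless $(g,\phi)$ is $m$-dimensional for
some $m$; see Lemma \ref{easy}. Our fibers are not small, and we make no claim
about Gromov-Hausdorff convergence of the total spaces.}
\end{remark}

The proof has two parts. We first approximate the left side of (\ref{SRF}) by a
sum $\sum d\psi_j\otimes d\psi_j$, where the $\psi_j$ solve heat equations with
prescribed growth rates. These rates are very large. We then realize the $\psi_j$
as small oscillations of the metric on fibers of large dimension. A shrinking
sphere or Stiefel manifold amplifies such oscillations, but only at a bounded
rate. The main observation is that a Stiefel manifold coupled to a growing field
amplifies them at exactly \emph{twice} the rate of that field. Iteration then
produces arbitrarily large rates.

Several ingredients are borrowed. Spheres of large dimension appear in
\cite[Section 6]{P}, the coupled flow (\ref{CF}) extends that of List
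\cite{List}, and reduction of Perelman's functional by symmetries is used in
\cite{Lo3}. The idea of obtaining universality from Nash's embedding theorem and
from extra dimensions appears in Tao's work on potential wells and the Euler
equation \cite{T1,T2}.

Section 2 collects general facts about quotients. Section 3 approximates super
Ricci flows by coupled flows. Sections 4 and 5 treat spheres and Stiefel
manifolds, and Section 6 completes the proofs.

\section{Quotients and coupled flows}

From now on, convergence means $C^\infty$ convergence on space-time, and
potentials are compared modulo functions of $t$. A function is \emph{caloric} if
it solves $\partial_tu=\Delta u$. We begin with the known direction of
Theorem \ref{main}.

\begin{lemma}\label{easy}
The quotient of an invariant Ricci flow of dimension $m>n$ is an $m$-dimensional
super Ricci flow, and $\widetilde\Delta(u\circ\pi)=(Lu)\circ\pi$ for
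$u\in C^\infty(M)$.
\end{lemma}

\pf Put $\tilde u=u\circ\pi$. Then $|\nabla\tilde u|^2=|\nabla u|^2\circ\pi$, and
$\pi$ sends the volume measure to $e^{-\phi}dv$. The function
$\widetilde\Delta\tilde u$ is $G$-invariant, so integration by parts identifies it
with $Lu$.

Choose $u$ independent of time, with any given gradient and with $\nabla^2u=0$ at
$(x,t)$. Compute
$\frac12(L-\partial_t)|\nabla u|^2-\langle\nabla u,\nabla Lu\rangle$ by Bochner's
formula on $M$ and on $M\times B$. At $(x,t)$ this gives
\[
\big(\tfrac12\partial_tg+Ric(L)\big)(\nabla u,\nabla u)=|\nabla^2\tilde u|^2 .
\]
The horizontal part of $\nabla^2\tilde u$ vanishes there, so its vertical trace is
$Lu=-\nabla\phi\cdot\nabla u$. The right side is therefore at least
$(\nabla\phi\cdot\nabla u)^2/(m-n)$. \epf

\noindent{\bf Reduction.} Given $(g,\phi)$ on a closed manifold, let $\eta_t$ be
the flow of $\nabla\phi$ with $\eta_0=\mathrm{id}$, and set
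\[
\St(g,\phi)=(\eta^*g,\ \phi\circ\eta).
\]
The map $\St$ is a homeomorphism for the $C^\infty$ topology. Its inverse is given
by the same formula with $-\nabla\phi$. We have
$\partial_t(\eta^*g)=\eta^*(\partial_tg+2\nabla^2\phi)$, so (\ref{SRF}) holds if and
only if $\eta^*g$ satisfies $\frac12\partial_tg+Ric\geq0$. Moreover
$\partial_tu=Lu$ if and only if $u\circ\eta$ is caloric for $\eta^*g$.

The quotient in Definition \ref{def} makes sense for any invariant family of
metrics and any closed base. We call its image under $\St$ the \emph{reduction} of
the family. For fixed manifolds, reduction is continuous.

Reduction can be done in stages. Let $X=M\times B$, and let $\wg$ on $X\times V$ be
invariant under $G\times G'$. Here $G'$ acts only on $V$, transitively, and the
projection to $X$ is $G$-equivariant. Let $(g_1,\phi_1)$ be the reduction of $\wg$
to $X$. Let $(g_2,\phi_2)$ be the reduction of $g_1$ to $M$, obtained with the
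diffeomorphisms $\zeta_t$. Regard the invariant function $\phi_1$ as a function on
$M$. Then
\begin{equation}\label{stages}
\mbox{the reduction of $\wg$ to $M$ is }(g_2,\ \phi_2+\phi_1\circ\zeta).
\end{equation}
Indeed, fiber volumes multiply, so the potentials of the two quotients add. The
first flow $\eta$ is $G$-equivariant and covers a flow $\bar\eta$ on $M$. By the
chain rule, $\bar\eta\circ\zeta$ is generated by the gradient of the sum of the
potentials.

\medskip
\noindent{\bf Coupled flows.} Let $X=M\times B$ and $G$ be as above, where $B$ may
be a point. A \emph{coupled flow} on $X$ consists of $G$-invariant metrics $g(t)$
and finitely many $G$-equivariant maps $\psi_j(t):X\to U_j$ into orthogonal
representations of $G$, such that on $[0,T]$
\begin{equation}\label{CF}
\partial_tg=-2Ric+2\sum_j\langle d\psi_j,d\psi_j\rangle,\qquad
\partial_t\psi_j=\Delta\psi_j+\lambda_j(t)\psi_j .
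\end{equation}
Here $\langle d\psi,d\psi\rangle$ is the pullback of the Euclidean metric. We call
$\psi_j$ a \emph{field} and $\lambda_j$ its \emph{rate}.

We repeatedly use the following standard consequence of the implicit function
theorem in parabolic H\"older spaces and Schauder estimates.

\begin{lemma}\label{stab}
On a closed manifold consider systems
\[
\partial_tY=g^{ab}\nabla^0_a\nabla^0_bY+\mathcal N_i(x,t,Y,\nabla^0Y),
\]
where $Y$ is a section of a vector bundle, the metric $g$ is one of its
components, and $\nabla^0$ is a smooth family of background connections. Suppose
that $\mathcal N_i\to\mathcal N$ locally smoothly and that the limit system has a
smooth solution $Y$ on $[0,T]$. If $Y_i(0)\to Y(0)$, then for large $i$ the
solutions $Y_i$ exist on $[0,T]$, are unique, and converge to $Y$.
\end{lemma}

To apply this to systems like (\ref{CF}), we add Lie derivatives along DeTurck's
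vector field \cite{D}
\[
Z^c=g^{ab}\big(\Gamma^c_{ab}-\Gamma^{0\,c}_{ab}\big),
\]
where $\Gamma^0$ belongs to the metric of the limit solution. Then $Z_i\to0$, so
convergence persists when this modification is undone. By uniqueness, symmetries
of the data are preserved.

\section{Approximation of super Ricci flows by coupled flows}

Put $\tau=T+2-t$. Fix $\chi\in C_c^\infty(0,1)$ with $\chi\geq0$ and $\int\chi=1$,
and let $\chi_\delta(r)=\delta^{-1}\chi(r/\delta)$.

For any smooth family of metrics on $M$ and any $s>0$, the values at time $s$ of
caloric functions on $[0,s]$ are dense in $C^\infty(M)$. Indeed, a distribution
annihilating them is the final value of a solution of the conjugate heat equation
which is smooth for $t<s$ and zero at $t=0$. This solution vanishes by backward
uniqueness for linear parabolic equations \cite{LM}. We call this fact
\emph{density of the range}.

\begin{proposition}\label{approx}
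Let $g_0(t)$ satisfy $\frac12\partial_tg_0+Ric(g_0)\geq0$ on $M\times[0,T]$. Then
$g_0$ is a limit of the metrics of coupled flows on $M$ whose rates are
\begin{equation}\label{rates}
\lambda_j=\frac N{2\tau}-\frac{l_j}{2(\tau-1)},
\end{equation}
where $N\geq2$ is a power of $2$ and the $l_j\geq0$ are integers. Both depend on
the approximating flow.
\end{proposition}

\pf Replacing $g_0$ by $(1+\eps t)\,g_0\big(\eps^{-1}\log(1+\eps t)\big)$, we may
assume that
\[
E_0:=\tfrac12\partial_tg_0+Ric(g_0)>0 .
\]
Extend $g_0$ to an interval $[t_0,T]$, with $t_0<0$, on which this still holds.
Apply Nash's embedding theorem \cite{N} to the metric $E_0(t)+dt^2$ on
$M\times[t_0,T]$ and restrict to time slices. This gives a smooth family
$\Phi_t:M\to\R^d$ with $\langle d\Phi_t,d\Phi_t\rangle=E_0(t)$.

\medskip
\noindent\emph{Step 1: fields which act for a short time.} For a large integer
$\nu$ put
\[
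\delta=1/\nu,\qquad \kappa=\delta^\nu,\qquad s_j=t_0+j\kappa\ \ (j\geq0),\qquad
a_j(t)=\kappa\chi_\delta(t-s_j).
\]
Then $\sum a_j\leq C$, and $|\sum a_j-1|\leq C\delta$ for $t\geq t_0+\delta$. Use
$g_0(t)$ as DeTurck background and consider
\begin{align}
\partial_tg&=-2Ric+\mathcal L_Zg+2E,& g(t_0)&=g_0(t_0),\label{d1}\\
\partial_tu_s&=g^{ab}\nabla^0_a\nabla^0_bu_s\quad(t\geq s),& u_s(s)&=\Phi_s,\label{d2}
\end{align}
where $E=\sum_ja_j\langle du_{s_j},du_{s_j}\rangle$. Between consecutive $s_j$ this
is a strictly parabolic system for $g$ and finitely many $u_{s_j}$. Note that
$g_0$ solves (\ref{d1}) with $E_0$ in place of $E$.

Fix $k>n/2+3$ and write $\|\cdot\|_k$ for the Sobolev norm of order $k$. As long
as $\|g-g_0\|_{k+1}$ stays below a small constant, the usual energy estimates give
\begin{align}
\|(g-g_0)(t)\|_{k+1}^2&\leq C\int_{t_0}^t\|E-E_0\|_k^2\,dt',\label{e1}\\
\|u_s(t)-\Phi_s\|_{k+1}&\leq C(t-s),\label{e2}
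\end{align}
with $C$ independent of $\nu$. In (\ref{e1}) one derivative of the forcing term is
absorbed by the dissipation. For (\ref{e2}), the difference $u_s-\Phi_s$ starts at
zero and solves (\ref{d2}) with the source $g^{ab}\nabla^0_a\nabla^0_b\Phi_s$, which
is bounded in $H^{k+1}$.

Since $a_j(t)\neq0$ only if $0<t-s_j<\delta$, estimate (\ref{e2}) gives
$\|E-E_0\|_k\leq C\delta$ for $t\geq t_0+\delta$, and $\|E-E_0\|_k\leq C$ before
that time. So $\|g-g_0\|_{k+1}\leq C\sqrt\delta$ by (\ref{e1}). By a continuity
argument, for large $\nu$ the solution exists on $[t_0,T]$. For every $k$ it
converges to $g_0$ in $H^k$, uniformly in $t$.

We next show by induction on $i$ that $\partial_t^ig$ is bounded in every $H^k$ on
$[t_0+i\delta,T]$, uniformly for large $\nu$. Assume this for all orders up to
$i$. For $s\geq t_0+i\delta$ put
\[
e(s,t)=\langle du_s(t),du_s(t)\rangle,\qquad \mathcal D=\partial_s+\partial_t .
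\]
For $j\leq i$, the function $\mathcal D^ju_s$ has initial value
$\partial_s^j\Phi_s$. It solves (\ref{d2}) with a source involving only lower
powers of $\mathcal D$ and at most $j$ time derivatives of the coefficients. Hence
$\mathcal D^ie$ is bounded in every $H^k$.

Also, $\partial_su_s$ solves (\ref{d2}) with initial value
$\partial_s\Phi_s-g^{ab}\nabla^0_a\nabla^0_b\Phi_s$. So $\partial_t^je$ and
$\partial_s\partial_t^je$ are bounded for $j\leq i$. Comparing a Riemann sum with
its integral, we obtain for $t\geq t_0+(i+1)\delta$
\begin{align*}
\partial_t^iE&=\partial_t^i\int\chi_\delta(t-s)\,e(s,t)\,ds+O(\kappa\delta^{-i-1})\\
&=\int\chi_\delta(r)\,(\mathcal D^ie)(t-r,t)\,dr+O(\kappa\delta^{-i-1}).
\end{align*}
This is bounded, and (\ref{d1}) then bounds $\partial_t^{i+1}g$. By interpolation,
$g\to g_0$ in $C^\infty(M\times[0,T])$.

Now undo the DeTurck modification on $[0,T]$, split the maps into real components,
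and relabel. We find that $g_0$ is a limit of solutions of
\begin{equation}\label{amp}
\partial_tg=-2Ric+2\sum_{j=1}^Ja_j(t)\,du_j\otimes du_j .
\end{equation}
Here $a_j\geq0$ is smooth on $\R$, and $u_j$ is caloric on an interval
$[s_j,T]\subset[0,T]$. If $s_j>0$, then $a_j$ vanishes near $[0,s_j]$.

\medskip
\noindent\emph{Step 2: all fields start at time zero.} Fix a solution of
(\ref{amp}) and an index $j$ with $s_j>0$. The metric on $[0,s_j]$ does not depend
on $u_j$. By density of the range for this metric, $u_j(s_j)$ is a limit of values
of caloric functions on $[0,s_j]$. Use these values in place of $u_j(s_j)$, keep
the starting values of the other functions, and solve again on $[s_j,T]$.

By Lemma \ref{stab}, applied between consecutive starting times, the new solutions
converge to the old one. They have one fewer positive starting time. By induction
we may assume that all $s_j=0$.

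\medskip
\noindent\emph{Step 3: the amplitudes.} The variable $x=(\tau-1)/\tau$ maps $[0,T]$
diffeomorphically onto a compact subinterval of $(0,1)$. On $[0,T]$ write
$a_j(t)=A_j(x)$, with $A_j\geq0$ smooth on $[0,1]$. The Bernstein polynomials of a
smooth function converge to it with all derivatives \cite{Lor}. Here they are
\[
\sum_{l=0}^NA_j\Big(\frac lN\Big)\binom Nlx^l(1-x)^{N-l}
=\sum_{l=0}^Nc_{jl}\,(\tau-1)^l\tau^{-N},\qquad c_{jl}\geq0 .
\]
Replace $a_j$ by this sum in (\ref{amp}), keep the initial data, and let
$N\to\infty$ through powers of $2$. The solutions converge by Lemma \ref{stab}.
Each is a coupled flow with the fields
\[
\psi_{jl}=c_{jl}^{1/2}(\tau-1)^{l/2}\tau^{-N/2}u_j,
\]
and the rate of $\psi_{jl}$ is $\frac N{2\tau}-\frac l{2(\tau-1)}$. \epf

The following linear statement will be used to prescribe the potential.

\begin{lemma}\label{dense}
For any smooth family of metrics on $M$, the finite sums
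$\sum_iu_i/(\theta_i-t)$, with $u_i$ caloric and $\theta_i>T$, are dense in
$C^\infty(M\times[0,T])$.
\end{lemma}

\pf Let $\mathcal C$ be the closure of this space. Differentiating in $\theta$
shows that the closed span of the functions $(\theta-t)^{-1}$ contains all their
positive powers, and hence all of $C^\infty[0,T]$. So $\mathcal C$ contains
$a(t)u$ for all smooth $a$ and all caloric $u$. By density of the range, it also
contains $a(t)u$ when $u$ is caloric only on $[s,T]$ and $a$ is supported in
$t>s$.

Given $w\in C^\infty(M\times[0,T])$, extend $w$ and the metrics to small negative
times. Let $u_s$ be caloric for $t\geq s$ with $u_s(s)=w(s)$. By Riemann sums,
$\mathcal C$ contains
\[
\int\chi_\delta(t-s)u_s(t)\,ds=\int\chi_\delta(r)\,u_{t-r}(t)\,dr .
\]
The function $u_{t-r}(t)$ is smooth up to $r=0$, where it equals $w(t)$. Hence
these integrals converge to $w$ as $\delta\to0$. \epf

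\section{Warped products with spheres of large dimension}

Spheres serve two purposes. They remove the negative term in (\ref{rates}), and
they change the potential while hardly changing the metric.

\begin{lemma}\label{sphere}
Let $(g,\psi_1,\dots,\psi_J)$ be a coupled flow on $X$ and let $\theta>T$. For
large $p$ there are $G\times O(p+1)$-invariant coupled flows on $X\times S^p$, with
rates
\[
\lambda_1+\frac1{2(\theta-t)},\ \lambda_2,\ \dots,\ \lambda_J,
\]
whose metrics, reduced to $X$, converge to $g$ as $p\to\infty$.
\end{lemma}

\pf Let $\xi:S^p\to\R^{p+1}$ be the inclusion. We look for a solution with metric
$g+e^{2\sigma}g_{S^p}$ and fields $\psi_1\otimes\xi,\psi_2,\dots,\psi_J$, where
$g,\sigma,\psi_j$ now denote unknowns on $X$. The quotient has potential
$\phi=-p\sigma$. The Ricci tensor of the warped product \cite[9.106]{Be} is
$Ric+\nabla^2\phi-p\,d\sigma\otimes d\sigma$ on $X$ and
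$(p-1-e^{2\sigma}L\sigma)g_{S^p}$ on the sphere. The field $\psi_1\otimes\xi$ pulls
the Euclidean metric back to $\langle d\psi_1,d\psi_1\rangle+|\psi_1|^2g_{S^p}$.

After applying $\St$, the system (\ref{CF}) is therefore equivalent to
\begin{align*}
\partial_tg&=-2Ric+2\textstyle\sum_j\langle d\psi_j,d\psi_j\rangle
+2p\,d\sigma\otimes d\sigma,\\
\partial_t\sigma&=\Delta\sigma-(p-1-|\psi_1|^2)e^{-2\sigma},\\
\partial_t\psi_1&=\Delta\psi_1+\Big(\lambda_1+\frac1{2(\theta-t)}-pe^{-2\sigma}\Big)\psi_1,
\end{align*}
together with the unchanged equations for $\psi_2,\dots,\psi_J$. Substitute
\begin{equation}\label{sub}
e^{2\sigma}=2(p-1)(\theta-t)\,e^{2y/p}.
\end{equation}
Then $2p\,d\sigma\otimes d\sigma=\frac2p\,dy\otimes dy$, the coefficient in the last
equation tends to $\lambda_1$, and
\[
\partial_ty=\Delta y+\frac{p(1-e^{-2y/p})+\frac p{p-1}|\psi_1|^2e^{-2y/p}}{2(\theta-t)} .
\]
As $p\to\infty$ the system converges to the original coupled flow, together with
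\begin{equation}\label{ylim}
\partial_ty=\Delta y+\frac{y}{\theta-t}+\frac{|\psi_1|^2}{2(\theta-t)} .
\end{equation}
This equation is linear, so it has a solution on $[0,T]$ with $y(0)=0$.
Lemma \ref{stab} completes the proof. \epf

\begin{lemma}\label{weight}
Let $(g',\phi')$ be the reduction to $M$ of an invariant Ricci flow $\wg$ on
$X=M\times B$. Let $u_1,\dots,u_r$ be caloric for $g'$, and let $\theta_i>T$. Then
there are invariant Ricci flows on $X\times(S^p)^r$ whose reductions to $M$
converge, as $p\to\infty$, to
\[
\Big(g',\ \phi'-\sum_i\frac{u_i}{\theta_i-t}\Big).
\]
\end{lemma}

\pf Repeat the last computation with $r$ spheres and no fields. Use (\ref{sub})
with $\theta_i$ and $y_i$ for the $i$-th sphere, and take
$y_i(0)=\theta_i^{-1}u_i(0)\circ\pi$. The reduction to $X$ has potential
$-\sum y_i$, modulo a function of $t$, and its metric converges to $\wg$.

By (\ref{ylim}), $y_i$ converges to $\tilde u_i/(\theta_i-t)$, where $\tilde u_i$ is
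caloric for $\wg$ with initial value $u_i(0)\circ\pi$. This function is
$G$-invariant. By Lemma \ref{easy} it descends to a solution of
$\partial_tu=Lu$ on the quotient, which $\St$ turns into $u_i$. Now apply
(\ref{stages}). \epf

\section{Stiefel manifolds and the doubling of rates}

\begin{proposition}\label{halve}
Let $N\geq1$ be an integer. Let $(g,\psi)$ be a coupled flow on $X$ with one field
$\psi:X\to U$, of rate $N/\tau$. Put $k=\dim U+1$, and let $V$ be the Stiefel
manifold of linear isometric embeddings $\xi:\R^k\to\R^p$.

For large $p$ there are $G\times O(p)$-invariant coupled flows on $X\times V$, with
one field $\Psi$ of rate $N/2\tau$, whose metrics, reduced to $X$, converge to $g$
as $p\to\infty$. If $N=1$, then $\Psi=0$, so these are Ricci flows.
\end{proposition}

\pf Write $\R^k=U\oplus\R e$, where $e$ is a unit vector fixed by $G$. The group
$O(p)$ acts on $V$ on the left, and $\gamma\in G$ acts on $X\times V$ by
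$(x,\xi)\mapsto(\gamma x,\xi\gamma^{-1})$. Put
\[
\eps=(p-k)^{-1/2},\qquad \lambda=\frac N{2\tau},\qquad
\rho=\frac1\lambda,\qquad \beta=\Big(1-\frac1N\Big)^{1/2}.
\]
Note that
\begin{equation}\label{rho}
\rho'=-\frac2N=-2+2\beta^2 .
\end{equation}
Matrices carry the norm $|a|^2=\tr(a^Ta)$. We use it to identify inner products on
$\mathfrak{so}(k)$ with positive operators.

\medskip
\noindent\emph{Step 1: invariant metrics and fields.} A tangent vector to $V$ at
$\xi$ splits into $\xi^Td\xi\in\mathfrak{so}(k)$ and $d\xi^\perp=(I-\xi\xi^T)d\xi$.
The isotropy group $O(p-k)$ acts trivially on the first part, and as $k$ copies of
the standard representation on the second. Hence the $O(p)$-invariant metrics on
$X\times V$, and the $O(p)$-equivariant maps to $\mathrm{Hom}(\R^k,\R^p)$, are
exactly
\begin{align*}
\wg&=g+\eps^{-2}\Big[q\big(\xi^Td\xi-A,\ \xi^Td\xi-A\big)
+\tr\big(d\xi^\perp H\,(d\xi^\perp)^T\big)\Big],\\
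\Psi&=\eps^{-1}\xi a .
\end{align*}
The data $(g,A,H,q,a)$ live on $X$. They consist of a metric $g$, an
$\mathfrak{so}(k)$-valued one-form $A$, a positive symmetric $k\times k$ matrix
$H$, an inner product $q$ on $\mathfrak{so}(k)$, and a $k\times k$ matrix $a$. Let
$\Omega=dA+A\wedge A$, and let $D$ be the covariant derivative defined by $A$.
Thus $Da=da+Aa$ and $DH=dH+[A,H]$.

Let $e_i$ be an $H$-orthonormal basis of $\R^k$, and $\omega_\mu$ a $q$-orthonormal
basis of $\mathfrak{so}(k)$. Write $e_i\wedge e_j=e_ie_j^T-e_je_i^T$. The scalar
curvature of a fiber is
\begin{align}
R_V={}&(\eps^{-2}+k-2)\tr H^{-1}-\frac14\sum_{i,j}q(e_i\wedge e_j,e_i\wedge e_j)\notag\\
&-\frac14\sum_\mu\tr\big(H^{-1}[\omega_\mu,H]\big)^2+\eps^2R(O(k),q).\label{RV}
\end{align}
This follows from the formula
$-\frac12\sum\mathcal B(X_i,X_i)-\frac14\sum|[X_i,X_j]|^2$ for the scalar curvature
of a compact homogeneous space \cite[7.39]{Be}. Here the brackets are projected to
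the tangent space, and $\mathcal B(X,X)=(p-2)\tr X^2$ is the Killing form.

In detail, the Killing form in the directions $d\xi^\perp$ gives the first term of
(\ref{RV}), and the brackets of two such directions give the second. The mixed
brackets, together with the part $(p-k)\tr X^2$ of $\mathcal B$ on
$\mathfrak{so}(k)$, give the third. What remains is the scalar curvature of $O(k)$.

The energy of $\Psi$ along the fiber is
$|d_V\Psi|^2=\eps^{-2}\tr(a^TH^{-1}a)+\sum_\mu|\omega_\mu a|^2$. Therefore
\[
R_V-|d_V\Psi|^2=\eps^{-2}\tr\big(H^{-1}(I-aa^T)\big)+S(H,q,a;\eps),
\]
where $S$ is smooth up to $\eps=0$ and
\begin{equation}\label{S0}
S(\rho I,q,\beta I;0)=\frac{k(k-2)}\rho-\frac{\tr q}{\rho^2}-\beta^2\tr q^{-1}.
\end{equation}

\medskip
\noindent\emph{Step 2: the reduced equations.} On $X\times V$ consider
\[
\mathcal F=\int\big(R+|\nabla f|^2-|d\Psi|^2+\lambda|\Psi|^2\big)e^{-f}dv,
\]
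with the measure $e^{-f}dv$ held fixed under variations. Give variations the
squared norm $\int(\frac14|\delta\wg|^2+|\delta\Psi|^2)e^{-f}dv$. By Perelman's first
variation formula \cite[Section 1]{P}, half the gradient of $\mathcal F$ is
\begin{equation}\label{grad}
\Big(-2\big(Ric+\nabla^2f-\langle d\Psi,d\Psi\rangle\big),\ \
\Delta\Psi-\nabla f\cdot\nabla\Psi+\lambda\Psi\Big).
\end{equation}
At each time we evaluate this at $f=v$, the logarithm of the fiber volume. A flow
line of (\ref{grad}), pulled back by the flow of $\nabla v$, solves (\ref{CF}) with
rate $\lambda$. By the formula for $\St^{-1}$, the reduction to $X$ of this solution
has metric $g$. So it suffices to construct flow lines of (\ref{grad}).

At an invariant pair, (\ref{grad}) is invariant. It can therefore be computed from
the restriction of $\mathcal F$ to invariant data. O'Neill's formula
\cite[9.37]{Be} gives
\begin{align*}
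R(\wg)={}&R(g)+R_V-|\nabla v|^2-2\Delta v-\tfrac14\tr(q^{-1}Dq)^2\\
&-\tfrac14\eps^{-2}\big(|\Omega|_q^2+\tr(H^{-1}DH)^2\big),
\end{align*}
where $|\Omega|_q^2=\sum_{a,b}q(\Omega_{ab},\Omega_{ab})$ in an orthonormal frame.
Put $f=v+w$. The terms containing $v$ cancel after integration by parts, and we
obtain $\mathcal F=\mathcal F'+\mathcal F''$ with
\begin{align*}
\mathcal F'&=\int_X\Big[R+|\nabla w|^2-\tfrac14\tr(q^{-1}Dq)^2+S\\
&\qquad\qquad-\eps^{-2}\Big(\tfrac14\tr(H^{-1}DH)^2+|Da|^2+\tfrac14|\Omega|^2_q\Big)\Big]e^{-w}dv_g,\\
\mathcal F''&=\eps^{-2}\int_X\Big[\tr\big(H^{-1}(I-aa^T)\big)+\lambda|a|^2\Big]e^{-w}dv_g .
\end{align*}
The gradient is taken at $w=0$, with $e^{-w}dv_g$ fixed. The squared norm of a
variation is the integral of
\begin{equation}\label{norm}
\tfrac14|\delta g|^2+\tfrac14\tr(q^{-1}\delta q)^2
+\eps^{-2}\Big(\tfrac14\tr(H^{-1}\delta H)^2+|\delta a|^2+\tfrac12|\delta A|_q^2\Big).
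\end{equation}

\medskip
\noindent\emph{Step 3: the limit $\eps\to0$.} Substitute
\[
H=\rho(I+2\eps h),\qquad a=\beta I+\eps b,\qquad A=\eps\alpha .
\]
Then $DH=2\rho\eps Dh$, $Da=\eps(Db+\beta\alpha)$ and
$\Omega=\eps(d\alpha+\eps\,\alpha\wedge\alpha)$. Thus, in the variables
$(g,\alpha,h,q,b)$, both $\mathcal F'$ and (\ref{norm}) are smooth up to $\eps=0$.
By (\ref{S0}), the integrand of $\mathcal F'$ at $\eps=0$ is, up to a constant,
\begin{align*}
R+|\nabla w|^2&-|dh|^2-|db+\beta\alpha|^2-\tfrac14|d\alpha|_q^2\\
&-\tfrac14\tr(q^{-1}dq)^2-\rho^{-2}\tr q-\beta^2\tr q^{-1}.
\end{align*}
At $\eps=0$, (\ref{norm}) becomes the nondegenerate form
\[
\tfrac14|\delta g|^2+\tfrac14\tr(q^{-1}\delta q)^2+|\delta h|^2+|\delta b|^2
+\tfrac12|\delta\alpha|_q^2 .
\]

Half the gradient of $\mathcal F''$ contributes $-2I+2aa^T$ to $\partial_tH$, and
$(\lambda-H^{-1})a$ to $\partial_ta$. By (\ref{rho}), the pair $(\rho I,\beta I)$
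solves this ordinary differential equation, so the terms of order $\eps^{-1}$
cancel. The resulting contributions to $\partial_th$ and $\partial_tb$ are,
respectively,
\[
\frac1\rho\Big(\frac2Nh+\beta(b+b^T)+\eps\,bb^T\Big),\qquad
\frac2\rho\,h(I+2\eps h)^{-1}(\beta I+\eps b).
\]
Hence the whole system is smooth up to $\eps=0$. At $\eps=0$, on data with
$\alpha=0$ and with $q$ constant in space, it reads
\begin{align*}
\partial_tg&=-2Ric+2\langle dh,dh\rangle+2\langle db,db\rangle,\\
\partial_th&=\Delta h+\rho^{-1}\big(\tfrac2Nh+\beta(b+b^T)\big),\\
\partial_tb&=\Delta b+2\beta\rho^{-1}h,\\
\partial_tq&=2\beta^2I-2\rho^{-2}q^2,\\
\partial_t\alpha&=-\beta\,q^{-1}(db-db^T).
\end{align*}
We claim that a solution on $[0,T]$ is given by the original metric $g$ and
\begin{equation}\label{sol}
h=\frac{\psi e^T+e\psi^T}{\sqrt{2(1+\beta^2)}},\qquad b=\beta h,\qquad
q=\rho I,\qquad \alpha=0 .
\end{equation}
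The equation for $\alpha$ holds because $b$ is symmetric, and the equation for $q$
is (\ref{rho}). Since $\frac2N+2\beta^2=2$, the equations for $h$ and $b$ both
follow from
\[
\partial_th=\Delta h+\frac2\rho h=\Delta h+\frac N\tau h,
\]
which is the equation satisfied by $\psi$. This is the doubling of the rate.
Finally, $\langle dh,dh\rangle+\langle db,db\rangle=\langle d\psi,d\psi\rangle$, which
gives the equation for $g$ and proves the claim.

\medskip
\noindent\emph{Step 4: solutions for small $\eps$.} To make the system strictly
parabolic we add Lie derivatives along two invariant vector fields on $X\times V$.

The first is the horizontal lift of DeTurck's field $Z$. It adds $\mathcal L_Zg$ to
$\partial_tg$, and only terms of first order, smooth in $\eps$, to the other
equations.

The second generates the gauge transformation
\[
\delta A=\eps D\vartheta,\qquad \delta H=-\eps[\vartheta,H],\qquad
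\delta a=-\eps\vartheta a,\qquad\mbox{where }\vartheta=g^{ab}\nabla^0_a\alpha_b,
\]
with the corresponding action on $q$. It adds $D\vartheta$ to $\partial_t\alpha$,
and terms of first order, smooth in $\eps$, to the equations for $h$, $b$ and $q$.
The principal part $-d^*d\alpha$ of the equation for $\alpha$ is thereby completed
to $g^{ab}\nabla^0_a\nabla^0_b\alpha$.

The modified system has the form required in Lemma \ref{stab}, and $Z$ and
$\vartheta$ vanish on the solution (\ref{sol}). Take the initial values of this
solution as initial data. For small $\eps$ we obtain solutions on $[0,T]$ which
converge to it. Undoing the two modifications changes $g$ only by diffeomorphisms
converging to the identity.

The initial data are $G$-equivariant, with $G$ acting on matrices by conjugation.
Hence $\wg$ is $G\times O(p)$-invariant, and $\Psi$ is equivariant for the action
$(\gamma,\gamma')\cdot\Psi=\gamma'\Psi\gamma^{-1}$. The group $G\times O(p)$ is
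transitive on $B\times V$. If $N=1$, then $\beta=0$ and $\Psi$ vanishes initially,
so it vanishes for all time. \epf

\section{Proofs of Theorem \ref{main} and its corollaries}

\noindent{\bf Proof of Theorem \ref{main}}. Lemma \ref{easy} shows that (ii)
implies (i).

For the converse, all fibers considered below are products of spheres and Stiefel
manifolds. Call a family of metrics on $M$ \emph{attainable} if it is a limit of
metrics of reductions of invariant Ricci flows. This is a closed condition. Call a
coupled flow on $X=M\times B$ attainable if the metric of its reduction to $M$ is
attainable. By (\ref{stages}) and the continuity of reduction, the coupled flow
given in Lemma \ref{sphere} or Proposition \ref{halve} is attainable as soon as the
flows constructed there are.

Fields with the same rate can be combined into one. Proposition \ref{halve} and
induction on $r$ thus show that every coupled flow, on any such $X$, with all rates
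equal to $2^r/\tau$ is attainable. Lemma \ref{sphere} with $\theta=T+1$ lowers one
of the integers $l_j$ in (\ref{rates}) by one. By induction on $\sum l_j$, every
coupled flow with rates (\ref{rates}) is attainable.

Now let $(g,\phi)$ satisfy (i) and put $(g_0,\phi_0)=\St(g,\phi)$. By
Proposition \ref{approx}, $g_0$ is attainable. So there is an invariant Ricci flow
whose reduction $(g',\phi')$ has $g'$ as close to $g_0$ as we wish.

By Lemma \ref{dense}, applied to $g'$, we can choose $\sum u_i/(\theta_i-t)$ as
close to $\phi'-\phi_0$ as we wish. Lemma \ref{weight} then gives invariant Ricci
flows whose reductions are arbitrarily close to $(g_0,\phi_0)$. Applying the
continuous map $\St^{-1}$ proves (ii).

Finally, the volume measure of $\wg_i$ evolves by the factor $-R(\wg_i)$, which is a
function on $M$. This measure projects to $e^{-\phi_i}dv_{g_i}$. Hence
$R(\wg_i)=\partial_t\phi_i-\frac12\tr\partial_tg_i$, and (\ref{scal}) follows. \epf

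\noindent{\bf Proof of Corollary \ref{transfer}}. Fix a super Ricci flow and test
functions for which the expression is defined. Take $\wg_i$ as in
Theorem \ref{main}. Each operation in the expression depends continuously on
$(g,\phi)$ and is unchanged by adding a function of $t$ to $\phi$. So the expression
is defined on $(g_i,\phi_i)$ for large $i$, and converges to its value on
$(g,\phi)$.

By Lemma \ref{easy}, each operation commutes with pullback by $\pi$. The value on
$(g_i,\phi_i)$ therefore equals the value on the Ricci flow $\wg_i$ with the pulled
back test functions, which is nonnegative. \epf

\noindent{\bf Proof of Corollary \ref{paths}}. For (a), put $\bar g=e^{-2Kt}g$ and
$d\bar t=e^{-2Kt}dt$. Then $\partial_{\bar t}\bar g=\partial_tg-2Kg$. This change of
variables commutes with taking quotients, up to a function of $t$ in the potential.
It reduces (a) to Theorem \ref{main}.

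For (b), by compactness $(e^{Ct}g,\phi)$ satisfies (\ref{SRF}) when $C$ is large.

For (c), join any two pairs $(g^0,\phi^0)$ and $(g^1,\phi^1)$ by a segment. By (b)
and the assumptions on $\mathcal I$, we get
$\mathcal I(g^0,\phi^0)\leq\mathcal I(g^1,\phi^1)$. Exchanging the two pairs gives
equality. \epf

\end{document}
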